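# Arnold diffusion for generic real-analytic potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Arnold's diffusion conjecture for real-analytic natural Hamiltonians $\frac12|y|^2+\varepsilon f(x)$ with any number $n\ge3$ of degrees of freedom. For a residual, full-measure set of analytic potentials and for all sufficiently small $\varepsilon$, there are orbits whose actions visit prescribed open subsets of the energy sphere in any prescribed order.

## 1. The result

Fix $n\ge3$ and $s>0$, let $\mathbb T^n=\mathbb R^n/2\pi\mathbb Z^n$, and consider
$$H_\varepsilon(y,x)=\tfrac12|y|^2+\varepsilon f(x).$$
Following Biasco and Chierchia [BC], let $\mathcal F$ be the Banach space of real functions with $\|f\|=\sup_k|f_k|e^{s|k|}<\infty$, where $|k|=\sum|k_i|$. A *random potential* is
$$f=f^0+\kappa\sum_k\xi_ke^{-s|k|}e^{ik\cdot x},$$
with $f^0\in\mathcal F$ and $\kappa>0$ fixed. Here $\xi_{-k}=\bar\xi_k$, and the $\xi_k$ are otherwise independent and uniform in the unit disc ($\xi_0$ in $[-1,1]$). For $f^0=0$ and $\kappa=1$ this is the measure of [BC], up to an irrelevant additive constant.

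Say that $f$ *diffuses* if for every finite family of nonempty open sets $O_i\subset S^{n-1}$ there is $\varepsilon_0>0$ with the following property. For **every** $0<\varepsilon<\varepsilon_0$ and every finite word $i_1,\dots,i_p$, there are an orbit in $\{H_\varepsilon=\frac12\}$ and times $t_1<\dots<t_p$ with $y(t_l)/|y(t_l)|\in O_{i_l}$ for all $l$.

**Main Theorem.** *The diffusing potentials form a residual subset of $\mathcal F$. Every random potential diffuses almost surely.*

Other positive energies follow by scaling. Take the $O_i$ to be small neighbourhoods of a fine net of totally irrational directions. This shows that, for each $\delta>0$ and all small $\varepsilon$, some orbit is $\delta$-dense in the whole energy surface.

### Previous results

Arnold gave the first example [A1] and conjectured that diffusion is the general case [A2].

For *smooth* perturbations of convex integrable systems, the conjecture is known in Mather's cusp-residual sense, which allows an exceptional set of $\varepsilon$. Bernard, Kaloshin and Zhang [BKZ] obtained drift of order one. Global diffusion is due to Kaloshin–Zhang [KZ] and Cheng [C] for $2\frac12$ and $3$ degrees of freedom, and to Cheng–Xue [CX] in general.

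In the *analytic* category, genericity is known when the unperturbed system already has hyperbolic structure: see Gelfreich–Turaev [GT], Chen–de la Llave [CL] and Delshams–Zhang [DZ]. Fayad, Paradela, Saprykina and Seara [FPSS] obtain drift in specially constructed analytic families, along sequences of parameter values.

Diffusion for generic analytic nearly integrable systems is listed as a fundamental open problem in [BC]. To my knowledge, even drift of order one was not known for them. The Main Theorem settles the problem for natural systems, with no exceptional small $\varepsilon$. It gives no estimate of $\varepsilon_0$ or of the diffusion time, and it does not treat perturbations depending on $y$.

### Method

The smooth proofs obtain nondegeneracy from bump functions that leave the Aubry sets unchanged. We instead use the concavity of the *finite-time* minimal action in the potential. Degeneracy produces many almost minimizing curves, and this is so improbable that a union bound covers all cohomology classes and all energies at once (§3). The argument is a quantitative development of ideas of Mañé [Mn] and Bernard–Contreras [BCo]. We cross multiple resonances by induction on dimension, using diffusion in the averaged system (§7).

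The connecting mechanisms of §4 adapt those of Mather [M] and Bernard [B], with Fathi's idea of double covers. The route through a double resonance in §6 is Mather's, as developed in [KZ], combined with Cheng's motion along an energy level [C]. We prove the versions we need.

## 2. Weak KAM theory and averaging

Rescaling momenta and time turns $\{H_\varepsilon=\frac12\}$ into the energy level $1/(2\varepsilon)$ of $\ddot x=-\nabla f(x)$. We study this system at large energy.

A *lattice* is a nonzero subgroup $\Lambda=\mathbb Z^n\cap V_\Lambda$, where $V_\Lambda$ is its real span. Let $\pi_\Lambda$ be the orthogonal projection onto $V_\Lambda$. The average $f_\Lambda=\sum_{k\in\Lambda}f_ke^{ik\cdot x}$ is a function on the flat torus $T_\Lambda=V_\Lambda/\pi_\Lambda(2\pi\mathbb Z^n)$.

For primitive $k\in\Lambda$, the *$k$-cover* is the double cover of $T_\Lambda$ on which $k\cdot x$ is defined modulo $4\pi$. Its deck involution is $\iota$. The letter $M$ denotes $T_\Lambda$ or such a cover.

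### 2.1. Standard facts

A *triple* $(f,\Lambda,c)$ is the system with potential $U=f_\Lambda$, together with a cohomology class $c\in V_\Lambda$. With $\alpha$ denoting Mather's function, the action is
$$\mathbb A(\gamma)=\int\big(\tfrac12|\dot\gamma|^2-U(\gamma)-c\cdot\dot\gamma+\alpha(c)\big)\,dt .$$
Let $d(x,y)$ be its infimum over curves from $x$ to $y$ in $M$. Let $h(x,y)$ be the lower limit of the fixed-duration infimum as the duration tends to infinity. Put
$$\varrho(x,y)=d(x,y)+d(y,x),\qquad \operatorname{def}_u(x,y)=u(x)+d(x,y)-u(y).$$
Then $\varrho$ is a pseudometric, $\operatorname{def}_u$ satisfies the triangle inequality, and $\operatorname{def}_u(x,y)+\operatorname{def}_u(y,x)=\varrho(x,y)$.

A curve is *calibrated* by $u$ if on each interval its action equals the increment of $u$. A *solution* is a function $u$ with $\operatorname{def}_u\ge0$ such that every point is the end of a calibrated ray $(-\infty,0]\to M$. *Forward solutions* are defined with forward rays. We use the following facts [F, CP].

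**(W1)** The function $\alpha$ is convex, $\min\alpha=\alpha(0)=\max U$, and $|\alpha(c)-\frac12|c|^2|\le\max|U|$. It is unchanged on covers, and $\alpha(c)$ is the only constant for which solutions exist. Normalized occupation measures of curves with bounded action and durations tending to infinity accumulate on minimizing measures. The rotation vectors of these measures are subgradients of $\alpha$ at $c$.

**(W2)** Solutions are Lipschitz and semiconcave, with constants depending only on $n$ and $\|U\|_{C^2}$. Minima of solutions are solutions. Calibrated curves are orbits of energy $\alpha(c)$. The set $G_u$ of final states of calibrated rays is the closure of the graph of $c+\nabla u$. The union $I(u)\subset M$ of complete calibrated orbits is compact. On it the velocity is the Lipschitz function $c+\nabla u$, and
$$|u(x+\xi)-u(x)-\nabla u(x)\cdot\xi|\le C|\xi|^2,$$
with the same uniformity of constants.

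**(W3)** The Aubry set $\mathcal A=\{x:h(x,x)=0\}$ lies in every $I(u)$. It contains the limit sets of calibrated rays and supports the minimizing measures, and $\varrho(x,\mathcal A)=0$ only if $x\in\mathcal A$. Its *static classes*, the classes of the relation $\varrho=0$, are compact, connected and invariant. Moreover,
$$u=\min_{a\in\mathcal A}\big(u(a)+d(a,\cdot)\big),\qquad h(x,y)=\min_{a\in\mathcal A}\big(d(x,a)+d(a,y)\big).$$
The function $h(x,\cdot)$ is a solution and $-h(\cdot,x)$ is a forward solution. If $v$ is a forward solution, then $\operatorname{argmin}(u-v)$ is a union of orbits of $I(u)$, and $\nabla u=\nabla v$ on it.

In particular, an orbit of $I(u)$ with both limit sets in one static class lies in $\mathcal A$.

### 2.2. Averaging

Write $(f_j,\Lambda_j,c_j)\to(f,\Lambda,c)$ if

- $f_j\to f$, $\Lambda\subset\Lambda_j$ and $\pi_\Lambda c_j\to c$;
- for each $k\in\mathbb Z^n\setminus\Lambda$, $|k\cdot c_j|\to\infty$ along those $j$ for which $k\in\Lambda_j$.

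A limit of limits is the limit of a diagonal sequence. We write $\pi=\pi_\Lambda$ and $\omega_j=c_j-\pi c_j$. The *moving frame* is $x=q+t\omega_j$. The next lemma holds on the tori and on the $k$-covers with $k\in\Lambda$.

**Lemma 1.** *Let $(f_j,\Lambda_j,c_j)\to(f,\Lambda,c)$.*

*(a) We have $\alpha_j(c_j)-\frac12|\omega_j|^2\to\alpha(c)$. Up to constants and subsequences, solutions $u_j$ converge uniformly to $u\circ\pi$, where $u$ is a solution; likewise for forward solutions. In the moving frame, orbits of $I(u_j)$ subconverge in $C^1_{\rm loc}$ to lifts, parallel to $V_\Lambda$, of orbits of $I(u)$.*

*(b) If $\mathcal A$ contains only finitely many minimal invariant sets, then $d_j(x,y)-d(\pi x,\pi y)\to0$ uniformly, and all limit points of $\pi\mathcal A_j$ lie in $\mathcal A$.*

*Proof.* In the moving frame the integrand of the action is
$$\tfrac12|\dot q|^2-\pi c_j\cdot\dot q-U_j(q+t\omega_j)+e_j,\qquad e_j=\alpha_j(c_j)-\tfrac12|\omega_j|^2=O(1).$$
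Integration by parts in each Fourier mode gives
$$\int\chi(t)\big(U_j(q+t\omega_j)-U(q)\big)\,dt\to0\tag{1}$$
on bounded intervals, uniformly when $\chi$ and the variations of $\chi$ and $q$ are bounded. The same holds for all derivatives of the potentials. By Gronwall's lemma, the finite-time flows in the moving frame converge in $C^1$, for bounded velocities, to those of $U$ on $\mathbb R^n$.

(a) By (W2) and the Hamilton–Jacobi equation, $c_j\cdot\nabla u_j$ is bounded. So $|k\cdot c_j|\,|\hat u_j(k)|\le C$, and every limit of $u_j$ has the form $u\circ\pi$. By (1), domination and calibration pass to the limit, with the constant $\lim e_j$. A limiting calibrated curve is parallel to $V_\Lambda$, since otherwise its projection would have smaller action. Finally, (W1) identifies $\lim e_j$.

(b) Fix $\tau>0$. By Weyl's criterion, the segment $\{t\omega_j:\tau\le t\le2\tau\}$ becomes dense in the fibre of $\pi$. Straight segments therefore give, for large $j$,
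$$d_j(x,y)\le C\tau\quad\text{whenever }\operatorname{dist}(\pi x,\pi y)\le2\tau.\tag{2}$$
Together with (1), this yields $d_j\le d+o(1)$.

For the converse, take a closed $\tau$-ball around one point of each of the $\nu$ minimal sets. By (W1), there is $T$ such that every curve of the limit system with duration $T$ and action at most $\max d+1$ meets one of these balls. Let $\gamma$ realize $d_j(x,y)$ up to $1/j$. By (1), each subarc of $\pi\gamma$ of duration $T$ meets a ball.

Whenever $\pi\gamma$ enters a new ball, delete the part up to its last visit to that ball. At most $\nu$ parts are deleted, and by (2) each has action at least $-C\tau$. At most $\nu+1$ arcs of duration at most $T$ remain, and (1) applies to them. Hence $d_j\ge d-C\nu\tau-o(1)$.

The last assertion follows because $\varrho_j$ vanishes along each orbit of $\mathcal A_j$. ∎

## 3. Typical potentials

We call $f$ *typical* if it satisfies the conclusions of Propositions 2, 4 and 5 for every lattice. Thus random potentials are almost surely typical, and typical potentials are dense.

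### 3.1. Finite-dimensional conditions

Suppose $\Lambda$ has rank two, and let $e\ge e_*:=\max U$. For a primitive homology class $g$, an *$(e,g)$-minimizer* is a shortest closed curve in the class $g$ for the Jacobi metric $\sqrt{2(e-U)}\,|dx|$. By Hedlund's theorem [Ba], its length is the maximum of $c\cdot g$ on $\{\alpha\le e\}$. (For $e=e_*$, pass to the limit.) Let $\Phi_e(g)$ be the face on which this maximum is attained.

When $\alpha(c)=e$, the infimum of the action of a closed curve over its parametrizations is its Jacobi length minus $\int c\cdot dx$. So for $c\in\Phi_e(g)$ every minimizer lies in the Aubry set. If $U$ has a unique, nondegenerate maximum $o$, a minimizer is therefore of one of two kinds. It is a simple closed orbit, or $e=e_*$ and it is a concatenation of finitely many *loops*, meaning simple orbits homoclinic to $o$.

**Proposition 2.** *Almost surely, $f_\Lambda$ has a unique maximum point $o$, which is nondegenerate. If $\Lambda$ has rank two, then in addition:*

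1. *the exponents at $o$ satisfy $0<\lambda_1<\lambda_2$;*
2. *for all $e\ge e_*$, the minimizers that are closed orbits are hyperbolic;*
3. *the loops occurring in minimizers are transverse in the energy level, and leave and reach $o$ at the weak rate $\lambda_1$;*
4. *each $(e_*,g)$-minimizer is unique up to the order of its loops.*

*Proof.* These conditions are familiar in the smooth category [CZ, KZ]. The following principle transfers them. If a finite system of equations is a submersion with respect to smooth variations $V$ of $U$, then it is one with respect to finitely many trigonometric polynomials. The conditional law of $f$ in these directions is absolutely continuous, so the theorems of Sard and Fubini give almost sure transversality. This is local, and countably many $C^r$ neighbourhoods suffice.

The principle applies directly to the conditions on $o$. For (3), variations supported near one point of a loop displace $W^u(o)$ arbitrarily relative to $W^s(o)$ in a Poincaré section. So almost surely these curves are transverse, and neither contains the point of the other that lies on a strong orbit.

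For (2), a minimizing closed orbit has no conjugate points. Hence each nearby point $z$ of a transversal is the base point of a unique nearby geodesic loop $\gamma_z$, whose length $F(z,e,U)$ is smooth. If $F_{zz}>0$, there is no periodic normal Jacobi field, and in the absence of conjugate points the orbit is hyperbolic. A degenerate minimum satisfies $F_z=F_{zz}=F_{zzz}=0$, which is three equations in the two unknowns $(z,e)$. The variation of $F$ is $-\int_{\gamma_z}V\,dt$. Its 3-jet in $z$ is arbitrary, because the $\gamma_z$ foliate a small box next to the transversal. So almost surely there is no degenerate minimum.

For (4), the nondegenerate closed orbits and loops continue smoothly with $U$. Two different minimizers contain one of these curves with different multiplicities. A variation supported near a point of that curve changes the difference of their lengths. ∎

### 3.2. Many almost minimizers are improbable

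For a trigonometric polynomial put $[V]=\sum|V_k|e^{s|k|}$. This norm is submultiplicative.

Fix real trigonometric polynomials $V_1,\dots,V_m$ on $T_\Lambda$ and numbers $L,\eta,\Theta>0$. Put
$$\ell(\gamma)=\Big(\int V_i(\gamma)\,dt\Big)_{i=1}^m .$$
A *problem* is a pair $(c,E)$ together with a set of curves in $M$, of bounded speed and duration, on which $|\ell|_\infty\le L$. It is *degenerate* for $f$ if the set contains curves $\gamma_0,\dots,\gamma_m$ such that

- each minimizes $\int(\frac12|\dot\gamma|^2-f_\Lambda-c\cdot\dot\gamma+E)\,dt$ over the set, up to an error less than $\eta$;
- $|\det(\ell(\gamma_i)-\ell(\gamma_0))_{i=1}^m|\ge\Theta$.

Degeneracy is an open condition on $f$ in the $C^0$ topology, so it is measurable.

**Lemma 3.** *Given $\mathcal N$ problems and $\sigma>0$, the probability that at least one of them is degenerate is at most*
$$C\,\mathcal N\,\Theta^{-1}(\eta L/\sigma)^{m/2}+C\sigma\sum_i[V_i],\qquad C=C(m,\kappa).$$

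*Proof.* Replace $f$ by $f+\sum t_iV_i$, with $t$ uniform in $Q=[-\sigma,\sigma]^m$. This changes the law, in total variation, by at most the second term.

Now fix $f$ and one problem. Let $-\phi(t)$ be the infimum of the perturbed functional, and set
$$Z=\{(t,p)\in Q\times[-L,L]^m:\ \phi(t')\ge\phi(t)+p\cdot(t'-t)-\eta\ \text{ for all }t'\}.$$
The fibre of $Z$ over $t$ is convex and contains $\ell(\gamma)$ for every $\eta$-minimizer $\gamma$. If the problem is degenerate at $t$, this fibre has volume at least $\Theta/m!$.

Any two points of $Z$ satisfy $(p-p')\cdot(t-t')\ge-2\eta$. Use the volume-preserving coordinates $(t,w)$ with $w=p+Lt/\sigma\in[-2L,2L]^m$. Two points of $Z$ with the same $w$ satisfy $|t-t'|^2\le2\eta\sigma/L$. Hence
$$\operatorname{vol}Z\le(4L)^m(8\eta\sigma/L)^{m/2}.$$
Divide by $(2\sigma)^m\Theta/m!$ and sum over the problems. ∎

**Proposition 4.** *Let $m=4n+5$. Almost surely, no class $c\in V_\Lambda$ admits the following configuration:*

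- *compact sets $Z_i'\subset Z_i\subset T_\Lambda$, $0\le i\le m$, with $Z_i'\cap Z_l=\emptyset$ for $l\ne i$;*
- *a constant $C$ and, for every large integer $q$, curves $\gamma_0,\dots,\gamma_m$ with speed and action at most $C$ and duration at most $Cq\log q$, such that $\gamma_i$ stays within $C/q$ of $Z_i$ and spends time at least $q$ in $Z_i'$.*

*Proof.* Given such a configuration, choose trigonometric polynomials $P_1,\dots,P_m\ge0$ with rational coefficients such that $P_i>1$ on $Z_i'$ and $P_i<\frac12$ on $Z_l$ for $l\ne i$. Put $N=\lceil\sqrt{\log q}\,\rceil$, $V_i=P_i^N$ and $R=\max[P_i]$. Then $\ell_i(\gamma_i)\ge q$, while $\ell_i(\gamma_l)=o(q)$ for $l\ne i$. So the determinant is at least $\Theta=q^m/2$.

Consider all curves obeying the stated bounds on speed and duration. For them we may take $L=q^{1+o(1)}$. Their actions are bounded below independently of $q$, so the $\gamma_i$ minimize up to $\eta=O(1)$. This remains true when $(c,\alpha(c))$ is rounded to a grid of mesh $q^{-2}$. Thus one of $\mathcal N=O(q^{2n+2})$ problems is degenerate.

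These problems depend only on $q$, the $P_i$ and an integer bounding the constants, including $|c|$ and $|\alpha(c)|$. With $\sigma=R^{-N}/N$, Lemma 3 bounds the probability by
$$q^{2n+2-m/2+o(1)}+O(1/N)\longrightarrow0.$$
So degeneracy for all large $q$ has probability zero. There are only countably many choices of the data. ∎

Apply this with $Z_i=Z_i'$ distinct minimal subsets of an Aubry set and $\gamma_i$ orbit segments in them. It follows that *every Aubry set has finitely many minimal sets, and hence finitely many static classes*. The same then holds on double covers. In particular, Lemma 1(b) applies whenever the limit potential is typical.

Call an orbit $\gamma$ *slim* if every family of pairwise $\delta$-separated arcs $\gamma([l,l+1])$, $l\in\mathbb Z$, has $O(1/\delta)$ members as $\delta\to0$. A *test pair* $(P,\beta)$ is a trigonometric polynomial $P\ge0$ on $T_\Lambda$ with a number $\beta>0$ such that $\beta[P]^2<1$.

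**Proposition 5.** *Almost surely the following holds for all $M$, all $c$, all solutions $u$ and all test pairs. Only finitely many slim orbits $\gamma$ of $I(u)$ satisfy*
$$\sup_tP(\gamma(t))>1,\qquad\limsup_{|t|\to\infty}P(\gamma(t))<\beta.$$

*Proof.* Suppose there are infinitely many. Increasing $P$ and $\beta$ slightly, we may take their coefficients rational. Put $R=[P]>1$, fix a rational $\beta_1\in(\beta,R^{-2})$, and choose $m$ so that
$$(\beta_1R^2)^{m/2}\beta_1^{-4n-2}<1.\tag{3}$$

*Choice of orbits.* There are finitely many minimal sets. So infinitely many of the orbits have a common backward limit point $a$ and a common forward limit point $b$.

For each orbit, the analytic function $P\circ\gamma$ attains its maximum at finitely many times. These times give a finite subset of $T_\Lambda$. By (W2), a point of $T_\Lambda$ lies on the projections of at most two of the orbits. We can therefore select $\gamma_0,\dots,\gamma_m$ whose finite sets $S_0,\dots,S_m$ are disjoint.

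Fix an integer $T_0$ with $\sup_{|t|\ge T_0}P(\gamma_i(t))<\beta$ for all $i$. Put $\mu_i=\int_{-T_0}^{T_0}P(\gamma_i)^Ndt$. As $N\to\infty$, we have $\mu_i\to\infty$, and the corresponding normalized measures concentrate on $S_i$. After relabelling, $\mu_0$ is the smallest of the $\mu_i$ for infinitely many $N$. We use only these $N$, and put $\delta=\beta_1^N$.

*Shortening the tails.* Start at $a$, and jump a distance at most $\delta$ onto a remote past arc of $\gamma_i$. After landing on the arc with index $l$, follow the orbit to the arc with index $l+2$. From there, jump to the last arc with index at most $-T_0-2$ that comes within $\delta$ of it. Repeat until the index exceeds $-T_0-2$.

The arcs from which we jump are pairwise $\delta$-separated. By slimness there are $O(1/\delta)$ jumps, and the total time is $O(1/\delta)$. Treat the future tail symmetrically, ending at $b$.

Absorb each jump by adding a linear function of time to the adjacent unit arc. By (W2), this contributes $O(\delta^2)$ to the action minus the increment of $u$. The resulting curve $\hat\gamma_i$ has duration $O(1/\delta)$, and it minimizes the action from $a$ to $b$ up to $O(\delta)$. It consists of $\gamma_i|_{[-T_0,T_0]}$ and two tails on which $P<\beta$.

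*The determinant.* Choose rational trigonometric polynomials $Q_1,\dots,Q_m$ such that $Q_l$ is within $1/(10m)$ of $1$ on $S_l$ and of $0$ on the other $S_i$. Put $V_l=P^NQ_l$. The tails contribute $O(\beta^N/\delta)=o(1)$ to $\ell$. So for large $N$, the matrix with rows $(\ell(\hat\gamma_i)-\ell(\hat\gamma_0))/\mu_i$ differs from the identity by at most $1/(4m)$ in each entry. Hence we may take $\Theta=1$, and also $L=O(R^N)$.

*The union bound.* Round $a$ and $b$ to a $\delta$-net, and round $(c,\alpha(c))$ to a grid of mesh $\delta^2$. This changes actions by $O(\delta)$. For each choice of rounded data, take all curves with those endpoints that obey the above bounds on speed, duration and $\ell$. One of these $\mathcal N=O(\delta^{-4n-2})$ problems is degenerate, with $\eta=O(\delta)$.

With $\sigma=R^{-N}N^{-2}$, Lemma 3 bounds the probability by
$$C\beta_1^{-(4n+2)N}\big(N^2(\beta_1R^2)^N\big)^{m/2}+CN^{-2}.$$
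This is summable by (3). By Borel–Cantelli, degeneracy for infinitely many $N$ has probability zero. Again there are only countably many choices of the data. ∎

Let $k_i$ be a basis of $\Lambda$. The polynomial
$$P_o=\sum_i\big(1-\cos k_i\cdot(x-o)\big)$$
vanishes only at $o$. Every nonconstant orbit leaves a fixed neighbourhood of $o$, and orbits tending to $o$ do so exponentially. Applying Proposition 5 to a large multiple of $P_o$ gives:

**(H)** *For typical $f$, only finitely many orbits of $I(u)$ tend to lifts of $o$ in both time directions.*

## 4. Connecting cohomology classes

Let $X$ be a closed, forward invariant set of states of $\ddot x=-\nabla f$. Say that $X$ *carries* $c\in\mathbb R^n$ if $G_u\subset X$ for some solution $u$ of $(f,\mathbb Z^n,c)$. It suffices to find $u$ on a double cover, because $\min(u,u\circ\iota)$ descends. Write $c\sim c'$ if the same sets $X$ carry $c$ and $c'$.

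We need a form of this relation that passes from an averaged system to the full system. Let $c,c'\in V_\Lambda$ have the same *energy* $\alpha(c)=\alpha(c')>\max f_\Lambda$. Two sequences
$$(f_j,\mathbb Z^n,c_j)\to(f,\Lambda,c),\qquad(f_j,\mathbb Z^n,c_j')\to(f,\Lambda,c')$$
are *matched* if $c_j'-c_j\in V_\Lambda$ and $\alpha_j(c_j)=\alpha_j(c_j')$. Write $c\approx c'$ if, for all matched sequences, $c_j\sim c_j'$ for large $j$. Call $c$ *free* if $c\approx c$. For $\Lambda=\mathbb Z^n$, constant sequences show that $\approx$ implies $\sim$.

**Lemma 6.** *(a) The relation $\approx$ is symmetric and transitive.*

*(b) Any two points of a connected set of free classes of one energy are related by $\approx$.*

*(c) Suppose $c\approx c'$ for $(f,\Lambda')$, and*
$$(f_m,\Lambda,b_m)\to(f,\Lambda',c),\qquad(f_m,\Lambda,b_m')\to(f,\Lambda',c').$$
*If $b_m$ and $b_m'$ are free, have the same energy and differ by an element of $V_{\Lambda'}$, then $b_m\approx b_m'$ for large $m$.*

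*Proof.* (a) The function $t\mapsto\alpha(tc')$ is strictly increasing near $t=1$. So by Lemma 1(a), any sequence $c_j$ converging to $c$ has a matched sequence $\omega_j+t_jc'$ with $t_j\to1$. Transitivity follows.

(b) A diagonal argument shows that a free class is related to all nearby classes of the same energy.

(c) Otherwise, for infinitely many $m$ there are matched sequences $c_{m,j}\not\sim c'_{m,j}$ converging to $b_m$ and $b_m'$. As in (a), choose
$$c''_{m,j}=c_{m,j}+b_m'-b_m+t_{m,j}c'$$
of the same energy, with $t_{m,j}\to0$ as $j\to\infty$. Since $b_m'$ is free, $c''_{m,j}\sim c'_{m,j}$ for large $j$. A diagonal sequence of the pairs $(c_{m,j},c''_{m,j})$ then contradicts $c\approx c'$. ∎

### 4.1. Gates

A *gate* for a solution $u$ is a compact smooth hypersurface $D\subset M$, possibly with boundary, such that

- every constant one-form is exact on $D$;
- the orbits of $I(u)$ avoid $\partial D$ and meet $D$ only transversally.

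Let $c_j,c_j'$ be matched sequences, both converging to $(f,\Lambda,c)$, where $\alpha(c)>\max f_\Lambda$. Primes refer to $c_j'$. Let $u_j\to u\circ\pi$ be $c_j$-solutions and let $D$ be a gate for $u$. Choose primitives $\psi_j\to0$ of $(c_j'-c_j)\cdot dx$ on $D$. Then
$$w_j(x)=\min_{y\in\pi^{-1}D}\big(u_j(y)-\psi_j(\pi y)+h_j'(y,x)\big)\tag{4}$$
is a $c_j'$-solution.

**Lemma 7.** *Let $w_j$ be differentiable at $x_j$, and suppose $-h_j'(\cdot,x_j)\to v\circ\pi$. Assume that $K=\operatorname{argmin}(u-v)$ meets $D$. Let $X_j$ be closed forward invariant sets containing the part of $G_{u_j}$ over a fixed neighbourhood of $K\cap D$. Then $(x_j,c_j'+\nabla w_j(x_j))\in X_j$ for large $j$.*

*Proof.* Fix a large $j$, and consider homotopy classes of curves from $\pi^{-1}D$ to $x_j$. Within one class, the $V_\Lambda$-component of the displacement is bounded, because constant forms are exact on $D$.

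Within one class, bounded action implies bounded duration. Otherwise some minimizing measure would have rotation vector orthogonal to $V_\Lambda$. Then $c_j'$ would minimize $\alpha_j$ on $c_j'+V_\Lambda$, contrary to Lemma 1(a) and $\alpha(c)>\alpha(0)$.

Consider the functional $u_j(\gamma(0))-\psi_j(\pi\gamma(0))+\mathbb A_j'(\gamma)$. Choose curves whose durations tend to infinity and whose values tend to $w_j(x_j)$. We may assume that their classes are distinct. Replace each by a minimizer in its class, with free duration. The durations still tend to infinity, since bounded action and duration allow only finitely many classes. So the values still tend to $w_j(x_j)$. These minimizers are orbits of energy $\alpha_j(c_j')$.

Let $y$, $p^-$, $p^+$ be limits of their initial points, initial velocities and final velocities. Then $y$ realizes (4). Varying the endpoints shows that $p^+-c_j'$ is a superdifferential of $w_j$ at $x_j$, and so equals $\nabla w_j(x_j)$. It also shows that $p^--c_j'$ is a subdifferential of $-h_j'(\cdot,x_j)$ at $y$.

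As $j\to\infty$, the point $\pi y$ approaches $K\cap D$. By (W3) and uniform semiconcavity, both $p^-$ and the velocities of $G_{u_j}$ over $y$ approach $c+\nabla u$ in the moving frame. This vector is transverse to $D$, and the point is interior.

Thus, for large $j$, the long minimizers start at interior points. By minimality, the initial velocity has the same tangential component as a state of $G_{u_j}$ over that point. The two velocities have the same norm, and their normal components have the same sign. So they coincide. The minimizers therefore lie in $X_j$, and so does $(x_j,p^+)$. ∎

**Corollary 8.** *If $\alpha(c)>\max f_\Lambda$ and every solution $u$ has a gate meeting every orbit of $I(u)$, then $c$ is free.*

*Proof.* Otherwise there are matched sequences and sets $X_j\supset G_{u_j}$ that do not carry $c_j'$. Along a subsequence, $u_j$ converges and we can form (4). Some state $(x_j,c_j'+\nabla w_j(x_j))$ lies outside $X_j$. Along a further subsequence this contradicts Lemma 7, since $K$ contains an orbit of $I(u)$. ∎

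### 4.2. Clusters

**Proposition 9.** *Let $f$ be typical and $\alpha(c)>\max f_\Lambda$. Suppose that, on a double cover, $\mathcal A$ is a union of nonempty compact "clusters" $\mathcal A^1,\dots,\mathcal A^\nu$ such that, for some $\tau>0$,*
$$\iota\mathcal A^i\cap\mathcal A^i=\emptyset,\qquad\operatorname{diam}_\varrho\mathcal A^i\le\tau,\qquad\varrho(\mathcal A^i,\mathcal A^l)>3\nu\tau\quad(i\ne l).$$
*Put $\Omega=\{\varrho(\cdot,\mathcal A)>\tau\}$. Suppose that each solution $u$ satisfies one of the following:*

*(i) only finitely many orbits of $I(u)$ meet $\Omega$;*

*(ii) $\nu=2$, and some gate $D\subset\Omega$ meets all orbits of $I(u)$ that meet $\Omega$.*

*Then $c$ is free.*

*Proof.* Suppose that $c_j,c_j'$ are matched and that $X_j$ carries $c_j$ but not $c_j'$. We pass to subsequences without comment. By Lemma 1(b), the projected Aubry sets of the two sequences converge to $\iota$-invariant sets $\mathcal B,\mathcal B'\subset\mathcal A$. Each meets at least two clusters. Let $A_j^i$ be the part of the Aubry set of $c_j$ that projects near $\mathcal A^i$.

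Say that a cluster $i$ meeting $\mathcal B$ is *held* for $(c_j)$ if there are solutions of the form
$$u_j^i=\min_{a\in A_j^i}\big(u_j^i(a)+d_j(a,\cdot)\big)$$
whose graphs over some neighbourhood of $A_j^i$ lie in $X_j$. Define the same notion for $(c_j')$.

*Step 1: sources.* Let $w_j\to w\circ\pi$ be solutions whose graphs near $A_j^i$ lie in $X_j$. By (W3) and Lemma 1(b), the cluster $i$ is held provided that
$$\operatorname{def}_w(a',a)>0\quad\text{for all }a\in\mathcal B\cap\mathcal A^i,\ a'\in\mathcal B\setminus\mathcal A^i.\tag{5}$$

For any solution $u$, every nonempty set of clusters contains a *source*: a cluster $l$ such that $\operatorname{def}_u>0$ on $\mathcal A^i\times\mathcal A^l$ for all other $i$ in the set. Otherwise there would be a cycle of connections with zero defect, which would put two clusters at distance at most $\nu\tau$. In particular, some cluster is held for $(c_j)$.

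*Step 2: gluing.* Let $J$ be a nonempty set of held clusters, with $u_j^i\to u^i\circ\pi$. Fix points $a_i\in\mathcal A^i$, and put $v_0=\frac1\nu\sum_{i=1}^\nu d(a_i,\cdot)$. Normalize so that $u^i(a_i)=v_0(a_i)$. Then $u^i\ge v_0(a_i)+d(a_i,\cdot)-\tau$. For distinct $i,l\in J$ and $a\in\mathcal A^l$, it follows that
$$u^i(a)-v_0(a)\ge\varrho(a_i,a_l)/\nu-2\tau>\tau\ge u^l(a)-v_0(a).\tag{6}$$
So $u_j=\min_{i\in J}u_j^i$ equals $u_j^i$ near $A_j^i$. Every $u_j$-calibrated ray accumulating on one of these $A_j^i$ therefore lies in $X_j$. If $J$ contains all clusters meeting $\mathcal B$, then $G_{u_j}\subset X_j$.

*Step 3: transfer.* We claim that if $\mathcal B'$ meets a cluster outside $J$, then some cluster outside $J$ is held for $(c_j')$.

Let $u=\min_{i\in J}u^i$. Call $z$ *good* if $\operatorname{def}_u(a',z)>0$ for all $a'$ in clusters outside $J$. Over a neighbourhood of a compact set of good points, $G_{u_j}\subset X_j$ for large $j$, because the rays ending there come from clusters in $J$.

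Let $a$ belong to a cluster outside $J$, and put $K_a=\{\operatorname{def}_u(\cdot,a)=0\}=\operatorname{argmin}(u+d(\cdot,a))$. We show that $K_a\cap\Omega$ contains a good point. Among the clusters outside $J$ that meet $K_a$, take a source $\mathcal A^p$ and a point $a''\in K_a\cap\mathcal A^p$. Some $a_0$ in a cluster of $J$ has $\operatorname{def}_u(a_0,a'')=0$. A Hausdorff limit of almost minimizing curves joins $a_0$ to $a''$ by a continuum in $K_{a''}\subset K_a$. Choose $z$ on it with $\varrho(z,\mathcal A^p)=2\tau$. Then $z\in\Omega$.

If $\operatorname{def}_u(a',z)=0$ with $a'$ in a cluster outside $J$, then $\operatorname{def}_u(a',a'')=0$, and so $a'\in\mathcal A^p$. This gives $\varrho(z,a')\le\tau$, a contradiction. So $z$ is good. When $\nu=2$, the same computation shows that all points of $K_a\cap\Omega$ are good.

In case (i), choose one good point in $\Omega$ on each orbit of $I(u)$ that has one. Let $D\subset\Omega$ consist of small disjoint transverse discs meeting $I(u)$ only at these points. In case (ii), use the given gate. In both cases, $K_a\cap D$ is nonempty and consists of good points.

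Define $w_j$ by (4), with limit $w\circ\pi$. If $\pi x_j\to a\in\mathcal B'$, then $h_j'(\cdot,x_j)\to d(\pi\,\cdot,a)$. By Lemma 7, the graph of $w_j$ lies in $X_j$ near those parts of the Aubry set of $c_j'$ that belong to clusters outside $J$. Moreover, on $\mathcal B'$,
$$w(a)=\min_{y\in D}\big(u(y)+d(y,a)\big)\ge u(a),$$
with equality in the clusters outside $J$.

Let $l$ be a source for $u$ among the clusters outside $J$ that meet $\mathcal B'$. We verify (5) for $l$ and $\mathcal B'$. If $\operatorname{def}_w(a',a)=0$, then $\operatorname{def}_u(a',a)=0$ and $w(a')=u(a')$. So $a'\in\mathcal A^i$ for some $i\in J$, and $\operatorname{def}_u(y,a')=0$ for some $y\in D$. Write $u(y)=u^{i'}(a_0)+d(a_0,y)$, with $i'\in J$ and $a_0\in\mathcal A^{i'}$. Then $u^{i'}(a')\le u(a')$, so $i'=i$ by (6). This gives $\varrho(y,a_0)\le\tau$, contradicting $D\subset\Omega$. The claim follows.

*Conclusion.* Apply the claim once, with $J$ a single cluster, to obtain a cluster held for $(c_j')$. Then apply it repeatedly to the pair $(c_j'),(c_j')$, until all clusters meeting $\mathcal B'$ are held. By Step 2, $X_j$ carries $c_j'$, a contradiction. ∎

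## 5. Classes near a regular averaged system are free

Let $f$ be typical. Call $c\in V_\Lambda$ *regular* if its Aubry set in $T_\Lambda$ has one of the following forms. In the last two, $\Lambda$ is required to have rank two.

- **(R1)** The point $o$.
- **(R2)** Finitely many hyperbolic closed orbits in one primitive class $g$, possibly together with $o$.
- **(R3)** The point $o$ and one loop, of class $g$, with the properties in Proposition 2(3).

The class $c=0$ is always of type (R1).

**Theorem 10.** *Let $(f_j,\Lambda_j,c_j)\to(f,\Lambda,c)$, where all potentials are typical, $c$ is regular and $|c_j|\to\infty$. In case (R1), assume $\operatorname{rank}\Lambda_j\le\operatorname{rank}\Lambda+2$. Otherwise assume that $\Lambda_j$ is a fixed lattice of rank three. Then $c_j$ is free for large $j$.*

Put $\Sigma_j=\pi^{-1}\mathcal A$. This is a $C^1$ submanifold: in case (R3) there is no cusp at $o$, because the velocity on $\mathcal A$ is Lipschitz. Under the hypotheses of the theorem, its components have dimension at most two.

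### 5.1. Two lemmas

The first lemma uses only convergence to a regular triple.

**Lemma 11.** *Given $\vartheta>0$, there are a neighbourhood $W$ of $\mathcal A$ and constants $r_0,C,\lambda>0$ such that the following holds for large $j$. Let $\gamma,\gamma'$ be lifted orbits of the same set $I(u_j)$, lying over $W$ at time $0$. Put $\Delta=\gamma'-\gamma$, and assume $0<|\Delta(0)|\le r_0$.*

*(a) Suppose $\Delta(0)$ makes an angle at least $\vartheta$ with $\Sigma_j$ (at a nearest point). Then in one of the two time directions, as long as both orbits stay over $W$,*
$$C^{-1}e^{\lambda|t-t'|}|\Delta(t')|\le|\Delta(t)|\le1\quad\text{for }t'\text{ between }0\text{ and }t.$$

*(b) If both orbits stay over $W$ for all time, then $\Delta(t)$ is not $O(e^{-\lambda|t|})$ in either time direction.*

*Proof.* *The splitting.* Regard the limit system on $\mathbb R^n$, and let $\mathcal S$ be the set of states $(x,v)$ for which $(\pi x,v)$ is an Aubry state. Along $\mathcal S$ there is a continuous invariant splitting $E^s\oplus E^c\oplus E^u$. The bundles $E^s$ and $E^u$ contract and expand exponentially and dominate $E^c$, which contains the positions and velocities orthogonal to $V_\Lambda$. This is clear in cases (R1) and (R2).

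Along a loop $\varphi$, let $E^u$ be spanned by the Jacobi field that is $O(e^{\lambda_2t})$ as $t\to-\infty$. It is not a multiple of $\dot\varphi$, so by transversality it grows as $t\to+\infty$. Its Wronskian with $\dot\varphi$ vanishes, and $\dot\varphi$ decays at the exact rate $\lambda_1$. Hence it cannot grow at the rate $\lambda_1$, and it grows at the rate $\lambda_2$. So $E^u$ tends to the strong unstable line of $o$ at both ends. Define $E^s$ symmetrically. By transversality $E^s\oplus E^u$ is symplectic, and we take $E^c$ to be its symplectic complement.

In all cases, short chords of $\mathcal S$ are nearly parallel to $E^c$. Also, let $H$ be the limit Hamiltonian. Then the position part of any vector in $E^c\cap\ker dH$ is tangent to $\pi^{-1}\mathcal A$.

*Limiting chords lie in $\ker dH$.* Let $j\to\infty$ and $\epsilon=|\Delta(0)|\to0$, with $\pi\gamma$ converging to an Aubry orbit $\varphi$. By (W2) and (1), $\Delta/\epsilon$ subconverges to a Jacobi field $Z$.

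Consider a continuous curve equal to $\gamma+\epsilon\xi^-$ on $[-T,0]$ and to $\gamma'+\epsilon\xi^+$ on $[0,T]$, where $\xi^\pm(\pm T)=0$. Its action is at least the increment of $u_j$. Expand this inequality to second order, using (W2) and (1). In the limit we obtain
$$\dot Z(0)\cdot\xi^+(0)\le C+Q(\xi^-)+Q(\xi^+),\qquad Q(\xi)=\tfrac12\int\big(|\dot\xi|^2-\nabla^2U(\varphi)\xi\cdot\xi\big),$$
whenever $\xi^-(0)=Z(0)+\xi^+(0)$.

Take $\xi^+=a(1-t/T)\dot\varphi$ and $\xi^-=a(1+t/T)\dot\varphi+(1+t)_+Z(0)$, with $a\in\mathbb R$. Since $\dot\varphi$ is a Jacobi field, integration by parts gives
$$a\big(\dot Z(0)\cdot\dot\varphi(0)-Z(0)\cdot\ddot\varphi(0)\big)\le C+C(a^2+|a|)/T.$$
Let $T\to\infty$ and then $a\to\pm\infty$. The bracket, which equals $dH(Z,\dot Z)$, must vanish.

*Cones.* It follows that, for small $W$ and $r_0$ and large $j$, a chord $\zeta=(\Delta,\dot\Delta)$ as in (a) has a definite angle with $E^c$. So for some fixed small $\theta>0$ it lies in one of the cones
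$$|\zeta^u|\ge\theta|\zeta^c+\zeta^s|,\qquad|\zeta^s|\ge\theta|\zeta^c+\zeta^u|.$$

By Lemma 1(a), states of $I(u_j)$ over a small $W$ are close to $\mathcal S$ in the moving frame. The flows converge in $C^1$. So a fixed-time map preserves the first cone and expands $\zeta^u$, for all chords shorter than some small $r_1$.

Shrink $W$ and $r_0$ so that the distances to $\mathcal S$ and the initial chord are much smaller than $r_1$. A chord of length comparable to $r_1$ is then nearly parallel to $E^c$, and so lies in neither cone. Hence a chord in the first cone keeps growing, but cannot reach that length while the orbits stay over $W$. The second cone is symmetric. This proves (a).

In (b), short chords can lie in neither cone. For small $\theta$ they therefore change at a rate close to the central rates, which are smaller than $\lambda$. ∎

*Under the hypotheses of Theorem 10, all orbits of $I(u_j)$ are slim for large $j$.* Indeed, by (W3) and Lemma 1(b), such an orbit lies over $W$ for $|t|\ge t_0$. Consider its points with $|t|\ge t_0+C\log(1/\delta)$. By Lemma 11(a), chords between them with length in $[\delta,r_0]$ are nearly tangent to $\Sigma_j$. So $O(\delta^{-2})$ balls of radius $\delta/3$ cover the orbit. Since the speed is bounded below, each unit arc meets at least $\text{const}/\delta$ of these balls, which gives slimness.

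**Lemma 12.** *Let $\Gamma\subset T_\Lambda$ be a finite union of closed analytic curves and points. Let $\theta_i=k_i\cdot x$, where $k_1,k_2\in\Lambda$ are independent. Suppose the image of a set $\mathcal H$ under $(\theta_1,\theta_2)$ contains infinitely many disjoint continuous graphs over one interval of $\theta_1$. Then there is a test pair with $P<\beta$ on $\Gamma$ and $\sup_{\mathcal H}P>1$.*

*Proof.* Consider
$$Q=\sum_{0\le a<N,\ 0\le b<J}q_{ab}e^{i(a\theta_1+b\theta_2)},\qquad\max|q_{ab}|=1.$$
Below, $C$ and $c_0>0$ do not depend on $J$ or $N$. Clearly $[Q]\le C_Je^{CN}$. Inverting the Vandermonde matrix on $J$ of the graphs, and then using Lagrange interpolation in $\theta_1$, gives $\sup_{\mathcal H}|Q|\ge C_J^{-1}e^{-CN}$.

Parametrize the $\nu$ components of $\Gamma$ analytically by the circle. The restrictions of $Q$ are bounded by $C_Je^{CN}$ on a fixed complex strip. Require their Fourier coefficients of order at most $NJ/(3\nu)$ to vanish. For large $N$ this imposes fewer than $NJ$ linear conditions, so some $Q$ satisfies them. For this $Q$,
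$$\sup_\Gamma|Q|\le C_Je^{CN-c_0JN}.$$
Put $P=2|Q|^2/\sup_{\mathcal H}|Q|^2$. If first $J$ and then $N$ are large, then $[P]^2\sup_\Gamma P<1$. ∎

### 5.2. Proof of Theorem 10 in cases (R1) and (R2)

Choose a primitive $k\in\Lambda$, with $k\cdot g=0$ when $g$ is present. On the $k$-cover, each component of the Aubry set has two disjoint lifts. These $\nu_0$ lifts are the static classes. Let $b_0>0$ be the least $\varrho$-distance between them, and put $\tau=b_0/(4\nu_0)$. By Lemma 1(b), for large $j$ the nonempty parts of $\mathcal A_j$ near these classes are clusters as in Proposition 9. This also holds in case (R3).

We verify condition (i). Suppose it fails for solutions $u_j\to u\circ\pi$.

Each orbit $\varphi$ of $I(u)\setminus\mathcal A$ admits a test pair with $P<\beta$ on $\mathcal A$ and $\sup P\circ\varphi>1$. In case (R1), use a multiple of $P_o$. In case (R2), $\varphi$ joins two different static classes. These are not the two lifts of $o$, which are separated by closed orbits that $\varphi$ cannot cross. So $\varphi$ spirals onto a closed orbit, and Lemma 12 applies.

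By compactness, finitely many test pairs serve all orbits of $I(u)$ that meet $\{\varrho(\cdot,\mathcal A)\ge\tau/2\}$. An orbit of $I(u_j)$ meeting $\Omega$ has a point with $\varrho_j(\cdot,\mathcal A_j)=\tau$. By Lemma 1, for large $j$ it therefore satisfies the inequalities of Proposition 5 for one of these test pairs. It is also slim. So there are only finitely many such orbits, a contradiction. ∎

### 5.3. Proof of Theorem 10 in case (R3)

Write the three-torus as $T_\Lambda\times\mathbb T$. The last angle $\theta$ is fast, and we orient it so that $\dot\theta>0$ on calibrated orbits. Project an annular neighbourhood of the curve $\mathcal A$ onto $\mathcal A$ along transverse segments, keeping $\theta$ fixed. This defines a projection $\mathrm{pr}$ onto $\Sigma=\mathcal A\times\mathbb T$. We use Lemma 11 with $\vartheta$ small.

On the base torus the limit system has a single static class, so $I(u)=\mathcal A$. Hence, for large $j$ and any solution $u^0$ of the $j$-th system on the base, $Y=I(u^0)$ lies close to $\Sigma$. By Lemma 11(a), $\mathrm{pr}$ is injective on $Y$.

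If $\mathrm{pr}(Y)\ne\Sigma$, then some transverse segment at some $\theta=\theta_0$ misses $Y$. Cutting the annulus at level $\theta_0$ along this segment gives a disc, which is a gate meeting every orbit of $Y$. If this happens for every $u^0$, Corollary 8 applies. So we may assume that some $Y$ is an invariant torus, homeomorphic to $\Sigma$ under $\mathrm{pr}$. Its return map to $\theta=0$ is a circle homeomorphism.

*Step 1: the rotation number is irrational.* Suppose it is rational. By Proposition 4, $Y$ has finitely many closed orbits, and all other orbits spiral onto them in both directions. Near any point, $\theta$ and a suitable integer angle are coordinates on $\Sigma$. By Lemma 11(a), they are locally injective on $Y$. Lemma 12 then gives a test pair with $P<\beta$ on the closed orbits and $P>1$ on an open subset of $Y$. This contradicts Proposition 5.

So $Y$ has a unique minimal set. Hence there is one static class, and $Y$ is the Aubry set. On the $k$-cover it lifts to two static classes $Y_1,Y_2$. We verify condition (ii) of Proposition 9. It suffices to do so for large $j$ along any sequence of solutions $u_j\to u\circ\pi$ on the cover.

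*Step 2: asymptotic phase.* Let $\gamma$ be an orbit of $I(u_j)$ lying over $W$ for $t\ge0$. We claim that there is a unique Aubry orbit $y$ with
$$|\gamma(t)-y(t)|\le Ce^{-\lambda t}\quad(t\ge0).$$
For large $T$, take the Aubry orbit with the same projection $\mathrm{pr}$ as $\gamma$ at time $T$. If it differs from $\gamma$, the growth in Lemma 11(a) cannot occur forward, so it occurs backward. This gives the estimate on $[0,T]$, and we let $T\to\infty$. Lemma 11(b) gives uniqueness, and hence continuous dependence on $\gamma$. The same holds in the past.

The same argument applies to the limit system itself. So all orbits of $I(u)$ tend to lifts of $o$ in both directions, and by (H) they are finite in number. Those outside $\mathcal A$ join the two static classes. They all do so in the same order, since otherwise these classes would be at $\varrho$-distance zero.

*Step 3: the candidate gate.* Across each of these heteroclinic orbits, choose a short transverse arc in $\{\varrho(\cdot,\mathcal A)>2\tau\}$ that meets $I(u)$ exactly once. We may assume that $W$ avoids these arcs. Their preimages are annuli in $\Omega$. For large $j$, the orbits of $I(u_j)$ avoid the boundaries of the annuli and cross them transversally. Every orbit meeting $\Omega$ crosses one of them.

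Let $K$ be the intersection of $I(u_j)$ with one annulus. If $K$ does not separate the two boundary circles, cut the annulus along an arc avoiding $K$. If this is possible for every annulus, we obtain the required gate. So suppose that $K$ separates. We shall contradict Proposition 4.

*Step 4: steering.* There is $T_0$ such that all orbits through $K$ lie over $W$ for $|t|\ge T_0$. Indeed, a later exit would produce, as $j\to\infty$, a heteroclinic orbit of $I(u)$ in the wrong order. In particular these orbits cross the annulus only once. Say that they go from $Y_1$ to $Y_2$. Step 2 gives a continuous past phase map $\pi^-:K\to Y_1$. Its lift has bounded displacement and commutes with $\theta\mapsto\theta+2\pi$.

Poincaré's semiconjugacy gives a continuous function $\Psi$ on the universal cover of $Y$ that is constant on orbits and monotone across them. Deck translations change $\Psi$ by an injective homomorphism $\mathbb Z^2\to\mathbb R$. Let $\chi\ne0$ be the change under $\theta\mapsto\theta+2\pi$.

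The lift of $K$ separates a strip, so it contains a closed connected set that is unbounded in both directions. Every compact interval is therefore the image under $\Psi\circ\pi^-$ of a continuum in this lift. Choose $m+1$ intervals that are disjoint modulo $\chi$, where $m=4n+5$. We obtain disjoint continua $K_0,\dots,K_m\subset K$.

*Every forward orbit of $Y$ meets $\pi^-(K_i)$ within a bounded time.* To see this, lift its initial point so that $\theta$ is very negative and $\Psi$ lies inside the $i$-th interval. The lifted orbit separates the plane, and the lifted continuum $\pi^-(K_i)$ has points on both sides. So they meet. The time bound is locally uniform, hence uniform.

*Step 5: cycles of bounded action.* The function $u_j-u^0$ is constant on each of $Y_1$ and $Y_2$. Let $b\ge0$ be the second value minus the first. For any curve from $Y_1$ to $Y_2$, the action exceeds the increment of $u^0$ by at least $b$. Applying $\iota$, the same holds from $Y_2$ to $Y_1$.

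The lifts of $Y$ separate the infinite cyclic cover on which $k\cdot x$ is real valued. Hence every curve satisfies
$$\mathbb A_j(\gamma)\ge\frac b{2\pi}\Big|\int_\gamma k\cdot dx\Big|-C.\tag{7}$$
The orbits through $K$ lie in one open slab between consecutive lifts of $Y$, and this slab embeds in the base. Choose the sign of $k$ so that they cross it in the positive direction.

Fix $i$ and a large integer $q$, and put $T=\lambda^{-1}\log q$. We work on the base torus. Starting anywhere on $Y$, Step 4 lets us wait a bounded time until the current point is the time $-T$ image of $\pi^-(z)$, for some $z\in K_i$. Jump onto the orbit of $z$, follow it on $[-T,T]$, and jump back onto $Y$. By Step 2, both jumps have size $O(1/q)$. Repeat this $q$ times, and absorb the jumps as in Proposition 5.

The resulting curve $\gamma_i$ has duration $O(q\log q)$, and
$$\mathbb A_j(\gamma_i)=qb+O(1),\qquad\int_{\gamma_i}k\cdot dx=2\pi q+O(1).$$
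Put $c^*=c_j+bk/2\pi$. By (7), $\alpha_j(c^*)\le\alpha_j(c_j)$. The curves $\gamma_i$ then show that equality holds and that their $c^*$-actions are bounded.

Let $Z_i$ be the union of $Y$ and the orbits through $K_i$. Let $Z_i'$ be the union of the time $[0,1]$ arcs issuing from $K_i$. This is a configuration excluded by Proposition 4. So the gate exists, and $c_j$ is free. ∎

## 6. Regular paths in rank two

Let $f$ be typical and let $\Lambda$ have rank two. Fix a primitive homology class $g$ and a primitive $k\in\Lambda$ with $k\cdot g=0$.

**Lemma 13.** *Suppose that the $(e,g)$-minimizers are closed orbits, or that the minimizer is a single loop. Then $\Phi_e(g)$ is a nondegenerate segment parallel to $k$. For classes in its relative interior, the Aubry set consists of the minimizers, together with $o$ if $e=e_*$. In particular, these classes are regular.*

*Proof.* By Proposition 2 there are finitely many minimizers. Fix $c\in\Phi_e(g)$ and work on the cylinder $V_\Lambda/\mathbb Zg$.

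Consider closed curves on the cylinder whose actions tend to zero and whose lengths stay bounded below. Decompose them into simple closed curves, each of nonnegative action. Contractible pieces have small total length, and pieces of class $-g$ cannot occur. So the curves accumulate only on lifts of minimizers.

Let $\Gamma_i$, $i\in\mathbb Z$, be the successive lifts of one minimizer, and let $a_i\in\Gamma_i$ lift one point. Let $b^\pm\ge0$ be the infimum of the action from $a_0$ to $a_{\pm1}$. A closed curve through $a_0$ and $a_1$ crosses a fixed circle disjoint from all lifts of minimizers. Hence $b^++b^->0$.

A closed curve on the torus with $\int k\cdot dx=\pm2\pi w$, $w\ge1$, has a periodic lift crossing all the $\Gamma_i$. Since each $\Gamma_i$ has zero action, the curve has action at least $wb^\pm$.

It follows that $c+tk\in\Phi_e(g)$ exactly when $-b^-\le2\pi t\le b^+$. In the interior of this interval, closed curves with $w\ne0$ have action bounded away from zero. The others lift to the cylinder, which identifies the Aubry set. ∎

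The *channel* $\mathcal C(g)$ is the union, over $e>e_*$, of the relative interiors of the $\Phi_e(g)$. We use the following criterion.

**(C)** *Suppose that $\alpha(c)>e_*$, that $c\cdot g>0$, and that $k\cdot dx$ is exact near the Aubry set of $c$. Then $c\in\mathcal C(g)$.*

Indeed, by Lemma 1(b) the hypotheses also hold for nearby classes $c'$. Their rotation vectors are orthogonal to $k$. They pair positively with $c'$, because $\alpha(c')>\alpha(0)$. So they are positive multiples of $g$. Thus $c\in\Phi_{\alpha(c)}(g)$, and $\alpha$ is locally constant in the direction $k$, which proves (C).

By (C), the channel is open. The map $c\mapsto c\cdot g$ sends it onto a half-line with connected fibres, so it is path connected. It contains $tg$ for large $t$, by (C) and the convergence $(f,\Lambda,tg)\to(f,\mathbb Zk,0)$.

Call two compact paths of classes *linked* if, for some $e_0>\max f_\Lambda$, each takes energies both above and below $e_0$, and every point of energy $e_0$ on the first is related by $\approx$ to every such point on the second. We use this term in any rank.

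**Lemma 14.** *For large $t$, either a path of regular classes joins $tg$ to $0$, or there are two linked paths of regular classes starting at $tg$ and at $0$.*

*Proof.* The convex set $F_0=\{\alpha=e_*\}$ contains $0$ in its interior, because the critical Jacobi metric vanishes only at $o$. Its interior classes are of type (R1). Indeed, for them, noncontractible closed curves have action bounded away from zero, and contractible ones have action at least their length.

Suppose the $(e_*,g)$-minimizer is a closed orbit or a single loop. Take $c_1$ in the relative interior of $\Phi_{e_*}(g)$. By Lemma 13 and (C), the segment from $0$ to slightly beyond $c_1$ is regular and ends in $\mathcal C(g)$. This gives the first alternative.

Otherwise the minimizer has at least two loops. Each has zero action for $c\in\Phi_{e_*}(g)$, so each is the minimizer in its own primitive class, and this class pairs positively with $c$. Since $g$ is primitive, two of these classes $g_1,g_2$ are independent. Therefore $\Phi_{e_*}(g)$ is a single point $c_*\in\Phi_{e_*}(g_1)$, and $\Phi_e(g)\to\{c_*\}$ as $e\downarrow e_*$.

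Let $u$ be a $c_*$-solution. Orbits of $I(u)$ cannot cross the two loops, so they have bounded lifts. Along them, $u+c_*\cdot x$ increases at the rate $|\dot x|^2$. Hence they all tend to $o$ in both directions, and by (H) they are finite in number.

Near $o$, the function $|x-o|^2$ is strictly convex along nonconstant orbits. So every nonconstant orbit of $I(u)$ meets a sufficiently small circle around $o$, always transversally. Also, no orbit of energy above $e_*$ stays inside this circle forever. By the compactness in Lemma 1(a), every solution of every class near $c_*$ with energy above $e_*$ has such a circle as a gate meeting all its complete calibrated orbits. These classes are free by Corollary 8.

Choose $c_1$ close to $c_*$ in the relative interior of $\Phi_{e_*}(g_1)$. As the path from $0$, take the regular segment ending slightly beyond $c_1$. For $e_0$ close to $e_*$, a short arc of $\{\alpha=e_0\}$ consists of free classes and contains both $\Phi_{e_0}(g)$ and the point of this segment with energy $e_0$. As the path from $tg$, take a path in $\mathcal C(g)$ ending below the energy $e_0$. By Lemma 6(b), the two paths are linked. ∎

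## 7. Induction on the dimension

Fix a typical $f$. Theorem 10, with limit $(f,A,0)$, gives for each lattice $A$ a number $N=N(A)$ with the following property.

**(F)** *A triple $(f',\Lambda,c)$ is free whenever:*

- *$f'$ is typical and $\|f'-f\|<1/N$;*
- *$\Lambda\supset A$ and $\operatorname{rank}\Lambda=\operatorname{rank}A+2$;*
- *$c\perp A$ and $|c|>N$;*
- *$|k\cdot c|>N$ for all $k\in\Lambda\setminus A$ with $|k|\le N$.*

It is essential that $N(A)$ does not depend on $\Lambda$.

Call all lattices of rank one *admissible*. A lattice $A$ of rank $q+1$ is admissible if it contains an admissible lattice $B$ of rank $q$ such that $A\setminus B$ has no vector with $|k|\le N(B)$. All but finitely many rank $q+1$ extensions of an admissible $B$ are admissible.

Let $\Lambda$ have rank $r\ge3$. An admissible $A\subset\Lambda$ of rank $r-2$ defines an *admissible circle*, the unit circle of $V_\Lambda\cap A^\perp$. Its *punctures* are the finitely many points orthogonal to some $k\in\Lambda\setminus A$ with $|k|\le N(A)$. Its other points are *ordinary*.

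**Lemma 15.** *Any two admissible circles of $\Lambda$ are joined by a finite chain of intersecting admissible circles. The ordinary points are dense in the unit sphere of $V_\Lambda$.*

*Proof.* Call two lattices of rank $q$ adjacent if together they span dimension at most $q+1$. For $q=r-2$, this means that their circles meet. We show by induction on $q\le r-2$ that the admissible sublattices of rank $q$ form a connected graph.

For $q=1$, all are adjacent. Extensions of the same lattice are adjacent. If $B,B'$ are adjacent of rank $q-1$, choose $k\in\Lambda$ outside finitely many proper subspaces, so that the extensions of $B$ and $B'$ by $k$ are both admissible. These extensions are adjacent, which completes the induction.

For density, let $O$ be an open subset of the sphere. Some rational hyperplane meets $O$. If $B$ is admissible of rank less than $r-2$ and $B^\perp$ meets $O$, then infinitely many rational hyperplanes of $V_\Lambda\cap B^\perp$ meet $O$. One of them corresponds to an admissible extension. Continuing, we obtain an admissible circle meeting $O$. ∎

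**Proposition 16.** *Let $\Lambda$ have rank $r\ge3$. Let $f_m\to f$ be typical and let $e_m\to\infty$. For a unit vector $\xi\in V_\Lambda$, let $c_m(\xi)$ be the positive multiple of $\xi$ that has energy $e_m$ for $(f_m,\Lambda)$. If $\xi,\xi'$ are ordinary points of admissible circles, then $c_m(\xi)\approx c_m(\xi')$ for large $m$.*

*Proof.* We use induction on $r$. Along a compact arc of ordinary points, the assertion follows from (F) and Lemma 6(b). By Lemma 15, it remains to pass a point $\xi_0$ that is a puncture or an intersection of two circles.

The lattice $\Lambda'=\Lambda\cap\xi_0^\perp$ has rank $r-1$. Consider two short arcs without punctures,
$$\xi_0\cos\phi+\eta_i\sin\phi,\qquad0<\phi\le\phi_0,\quad i=1,2,$$
on the circles of $A_1$ and $A_2$, which may coincide. Here $\eta_i$ is a unit vector of $V_{\Lambda'}\cap A_i^\perp$. Let $\xi_i$ be their far ends. We must prove that $c_m(\xi_1)\approx c_m(\xi_2)$.

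Let $k\in\Lambda\setminus A_i$ with $|k|\le N(A_i)$. If $k\in\Lambda'$, then $k\cdot\eta_i\ne0$. Otherwise $k\cdot\xi$ is bounded away from zero on the arc. So (F) gives $t_0$ such that, for large $m$, the class $c_m(\xi)$ is free at every point of the $i$-th arc where $c_m(\xi)\cdot\eta_i\ge t_0$.

For $p$ in a compact subset of $V_{\Lambda'}$, define its *lift*
$$b_m(p)=p+\lambda_m(p)\xi_0,$$
where $\lambda_m(p)>0$ is chosen so that the energy is $e_m$. By convexity, the lift is unique and continuous in $p$. If $p_m\to p$, then $(f_m,\Lambda,b_m(p_m))\to(f,\Lambda',p)$. Writing $\alpha'$ for Mather's function of $f_{\Lambda'}$, Lemma 1(a) gives, uniformly,
$$\tfrac12\lambda_m(p)^2=e_m-\alpha'(p)+o(1).\tag{8}$$

We have $|c_m(\xi)|=(1+o(1))\sqrt{2e_m}$. So for $t$ in a compact subset of $[2t_0,\infty)$ and large $m$, an arc of free classes joins $b_m(t\eta_i)$ to $c_m(\xi_i)$. Thus
$$b_m(t\eta_i)\approx c_m(\xi_i).\tag{9}$$

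Next, *if two linked paths in $V_{\Lambda'}$ have free lifts for large $m$, then these lifts are related by $\approx$ for large $m$*. Indeed, let $e_0$ be the linking energy. By (8), each lift contains a point with $\lambda_m=\sqrt{2(e_m-e_0)}$. These two points differ by an element of $V_{\Lambda'}$. Along subsequences they converge to points of energy $e_0$ on the two paths. Now apply Lemma 6(c) and (b).

*The case $r=3$.* Here $\Lambda'$ has rank two, and $\eta_i$ is the direction of a primitive homology class. By Theorem 10 and compactness, paths of regular classes have free lifts for large $m$. Lemma 14 therefore gives $b_m(t\eta_i)\approx b_m(0)$ for a large fixed $t$ and $i=1,2$. We conclude by (9).

*The case $r\ge4$.* Let $B_i\subset A_i$ be as in the definition of admissibility. Then $\eta_i$ lies on the admissible circle of $B_i$ in $\Lambda'$. It is an ordinary point of that circle, because $\Lambda'\cap\eta_i^\perp=A_i$ and $A_i\setminus B_i$ has no vector with $|k|\le N(B_i)$.

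Apply the induction hypothesis to $\Lambda'$ and the constant sequence $f$. It gives $t_1,t_2>2t_0+1$ with $t_1\eta_1\approx t_2\eta_2$ for $(f,\Lambda')$. The segments $[t_i-1,t_i+1]\,\eta_i$ are then linked, and their lifts are free. We conclude again by (9). ∎

### Proof of the Main Theorem

Let $f$ be typical, and choose ordinary points $\xi_i\in O_i$ for $\Lambda=\mathbb Z^n$. By Proposition 16, there are a neighbourhood $\mathcal U$ of $f$ and an energy $E_0$ with the following property. For every typical $f'\in\mathcal U$ and every $E\ge E_0$, the classes $c_i$ of energy $E$ in the directions $\xi_i$ are all related by $\sim$.

By (W2), the velocities of $G_u$ lie within a bounded distance of $c_i$ for every $c_i$-solution $u$. After enlarging $E_0$, their directions lie in $O_i$.

Fix a word $i_1,\dots,i_p$. We show by descending induction on $l$ that, for every $c_{i_l}$-solution $u$, some orbit starting in $G_u$ visits $O_{i_l},\dots,O_{i_p}$ in order. This is clear for $l=p$.

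For $l<p$, let $X$ be the closure of the union of the time-$t$ images of $G_u$ over $t\ge1$. It contains $G_u$, because $G_u$ is backward invariant. So it contains $G_{u'}$ for some $c_{i_{l+1}}$-solution $u'$. The states whose forward orbits realize the rest of the word form an open set, which meets $G_{u'}$ by induction. Hence some orbit starting in $G_u$ enters this open set at a positive time.

Since $E=1/(2\varepsilon)$, every typical potential diffuses. This proves the almost sure statement.

For the residual statement, fix a finite family of sets from a countable base of the sphere. Realizing a given word at every energy of a compact interval is an open condition on the potential. For intervals in $[E_0,\infty)$, it holds on the dense set of typical $f'\in\mathcal U$. So the potentials realizing all words at all energies $E\ge E_0$ are residual in $\mathcal U$.

The union of the neighbourhoods $\mathcal U$ is open and dense. By Banach's category theorem, the conclusion for this finite family holds on a residual subset of $\mathcal F$. Intersecting over the countably many families completes the proof. ∎

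## References

[A1] V. I. Arnold, *Instability of dynamical systems with several degrees of freedom*, Soviet Math. Dokl. 5 (1964).

[A2] V. I. Arnold, *The stability problem and ergodic properties for classical dynamical systems*, Proc. ICM, Moscow, 1966.

[Ba] V. Bangert, *Mather sets for twist maps and geodesics on tori*, Dynamics Reported 1 (1988).

[B] P. Bernard, *The dynamics of pseudographs in convex Hamiltonian systems*, J. Amer. Math. Soc. 21 (2008).

[BCo] P. Bernard, G. Contreras, *A generic property of families of Lagrangian systems*, Ann. of Math. 167 (2008).

[BKZ] P. Bernard, V. Kaloshin, K. Zhang, *Arnold diffusion in arbitrary degrees of freedom and normally hyperbolic invariant cylinders*, Acta Math. 217 (2016).

[BC] L. Biasco, L. Chierchia, *Global properties of generic real-analytic nearly-integrable Hamiltonian systems*, arXiv preprint, 2023.

[CL] Q. Chen, R. de la Llave, *Analytic genericity of diffusing orbits in a priori unstable Hamiltonian systems*, arXiv:2103.03847.

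[C] C.-Q. Cheng, *Arnold diffusion in nearly integrable Hamiltonian systems*, arXiv:1207.4016; *Dynamics around the double resonance*, Cambridge J. Math. 5 (2017).

[CX] C.-Q. Cheng, J. Xue, *Arnold diffusion in nearly integrable Hamiltonian systems of arbitrary degrees of freedom*, arXiv:1503.04153.

[CZ] C.-Q. Cheng, M. Zhou, *Hyperbolicity of minimal periodic orbits*, arXiv:1302.4889.

[CP] G. Contreras, G. Paternain, *Connecting orbits between static classes for generic Lagrangian systems*, Topology 41 (2002).

[DZ] A. Delshams, K. Zhang, *Generic global diffusion for analytic uncoupled a priori unstable systems*, arXiv:2412.11349.

[F] A. Fathi, *Weak KAM Theorem in Lagrangian Dynamics*, lecture notes, 2008.

[FPSS] B. Fayad, J. Paradela, M. Saprykina, T. M. Seara, *On the density of Lyapunov unstable elliptic equilibria*, arXiv:2609.03722.

[GT] V. Gelfreich, D. Turaev, *Arnold diffusion in a priori chaotic symplectic maps*, Comm. Math. Phys. 353 (2017).

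[KZ] V. Kaloshin, K. Zhang, *Arnold Diffusion for Smooth Systems of Two and a Half Degrees of Freedom*, Ann. of Math. Studies 208, 2020.

[Mn] R. Mañé, *Generic properties and problems of minimizing measures of Lagrangian systems*, Nonlinearity 9 (1996).

[M] J. Mather, *Variational construction of connecting orbits*, Ann. Inst. Fourier 43 (1993).
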